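\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\act}{act}
\DeclareMathOperator{\pas}{pas}

\begin{document}

\title{Singular sets of minimizing harmonic maps\\ across an interface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study energy minimizing harmonic maps from a domain whose metric jumps across a hypersurface. We show that the codimension three estimate of Schoen and Uhlenbeck fails already for two constant metrics, arbitrarily close to the Euclidean one, separated by a plane in $\R^3$. For a suitable smooth closed target and suitable boundary values, every minimizer is singular on a Cantor set of positive dimension, and this persists under perturbation of all the data. We also prove that the estimate holds whenever the metrics induced on the interface are ordered. In that case three-dimensional minimizers have no singularities on the interface.
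\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge3$, be a bounded domain which a $C^{1,1}$-hypersurface $\Gamma$ cuts into two open pieces $\Omega^\pm$. Let $g$ be a Riemannian metric that is Lipschitz continuous up to $\Gamma$ on each piece and may jump across $\Gamma$. The example to keep in mind is $\Omega=B_1\subset\R^3$, $\Gamma=\{x_3=0\}$, and
\begin{equation}\label{model}
g_\kappa=\begin{cases}\diag(1-\kappa,\,1+\kappa,\,1-\kappa^2)& x_3>0,\\ \diag(1+\kappa,\,1-\kappa,\,1-\kappa^2)& x_3<0,\end{cases}
\end{equation}
with $\kappa>0$ small. It describes two pieces of one slightly anisotropic material, glued together after a quarter turn. Let $(N,h)$ be a smooth closed Riemannian manifold. With $A=\sqrt{\det g}\,g^{-1}$, the energy of $U\in H^1(\Omega,N)$ is
\[
E(U;\Omega)=\int_\Omega|\nabla U|_A^2\,dx,\qquad |\nabla U|^2_A=A^{ij}\langle\partial_iU,\partial_jU\rangle .
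\]

\begin{definition}
$U$ is a \emph{minimizing harmonic map}, or a \emph{minimizer}, if no compactly supported change of $U$ lowers its energy. When boundary values are prescribed, all maps with these boundary values are admitted as competitors. The singular set $\sing U$ consists of the points that have no neighborhood on which $U$ is continuous.
\end{definition}

For smooth metrics, Schoen--Uhlenbeck \cite{SU1} proved that $\dim\sing U\le n-3$, and that $\sing U$ is discrete if $n=3$. Naber--Valtorta \cite{NV} showed that it has locally finite $\mathcal H^{n-3}$-measure. Both results rest on the monotonicity formula.

Less is known for discontinuous metrics, which arise in composite materials (see Li--Nirenberg \cite{LN}). For bounded measurable $g$, Shi \cite{Sh} proved that $\mathcal H^{n-2}(\sing U)=0$. Cheng \cite{C} improved this to $\dim\sing U<n-2$ under a bound on the scaled energies. For maps that are not minimizing, see Ishizuka--Wang \cite{IW}. The present setting is that of Li--Wang \cite{LW}. They assumed that the two limits of $g$ on $\Gamma$ satisfy
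\begin{equation}\label{jump}
g^+(x)=k(x)\,g^-(x),\qquad k(x)\ne1 .
\end{equation}
From this they derived a monotonicity inequality, and proved that stationary harmonic maps are Lipschitz and piecewise $C^{1,\alpha}$ outside a closed $\mathcal H^{n-2}$-null set. For stationary maps the bound $n-3$ is false even on Euclidean domains, by recent examples of Jiang--Li--Yu \cite{JLY}; those maps are not claimed to be minimizing.

This leaves the question of whether the Schoen--Uhlenbeck theorem survives an interface. Our main result says that it does not, even when the interface is flat, the two metrics are constant and the jump is arbitrarily small.

\begin{theorem}\label{thm1}
For every sufficiently small $\kappa>0$ there exist a smooth metric $h$ on $N=\Sp\times\Sp\times\mathbb T^2$, a smooth map $\phi:\partial B_1\to N$, and numbers $d_0,\epsilon>0$ with the following properties.
\begin{itemize}
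\item[(i)] For every minimizing harmonic map $U:(B_1,g_\kappa)\to(N,h)$ with boundary values $\phi$, the set $\sing U\cap\Gamma$ contains a Cantor set of Hausdorff dimension at least $d_0$.
\item[(ii)] The same holds if $g_\kappa$ and $h$ are replaced by a measurable metric and a smooth metric that lie within a factor $1+\epsilon$ of them, and $\phi$ by a map within distance $\epsilon$ of it in $H^1(\partial B_1)$.
\end{itemize}
Moreover, for every $n\ge3$ there is a minimizing harmonic map into $(N,h)$, for a metric that is constant on each side of a hyperplane in $\R^n$, with $\dim\sing U\ge n-3+d_0$.
\end{theorem}

The second result identifies the feature of \eqref{model} that is responsible. It is not the failure of \eqref{jump}, but the fact that the jump has no sign.

\begin{definition}
Let $\gamma^\pm$ be the metrics induced on $\Gamma$ by $g^\pm$, and put $a^\pm=\det(\gamma^\pm)\,(\gamma^\pm)^{-1}$ in local coordinates. The jump of $g$ is \emph{ordered} if $a^+-a^-$ is positive or negative definite at every point of $\Gamma$.
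\end{definition}

This condition does not depend on the coordinates. For $n=3$ it says that $\gamma^+-\gamma^-$ is definite. It follows from \eqref{jump}, whereas for \eqref{model} we have $\gamma^+-\gamma^-=\diag(-2\kappa,2\kappa)$.

\begin{theorem}\label{thm2}
Suppose that the jump of $g$ is ordered. Let $U$ be a minimizing harmonic map from $(\Omega,g)$ to any closed manifold. Then:
\begin{itemize}
\item[(i)] $\dim\sing U\le n-3$;
\item[(ii)] if $n=3$, then $\sing U$ is discrete and does not meet $\Gamma$;
\item[(iii)] if $n\ge4$ and \eqref{jump} holds, then $\dim(\sing U\cap\Gamma)\le n-4$.
\end{itemize}
\end{theorem}

Two questions remain open. The number $d_0$ that we obtain is small, and we do not know the largest possible dimension. Also, Theorem \ref{thm1} covers an open set of unordered jumps, but not all of them.

To prove Theorem \ref{thm1} we build a singular point that reproduces itself under blow-up. There are three difficulties.

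The first is to find a singularity that stays on $\Gamma$. We show that, for a suitable metric on $\Sp$, a perturbation of the hedgehog $x/|x|$ is minimizing, is pinned to $\Gamma$, and attracts all nearby minimizers under blow-up. The minimality proof adapts the stability estimate modulo translations of Bousquet--Lamy \cite{BL}. As in their work, we use an argument of Almgren--Lieb \cite{AL} to reduce to maps with one singular point. The decay is proved by linearization, as in \cite{Si}.

The second is to make the energy density grow as the scale decreases, which a monotonicity formula would forbid. We couple the hedgehog to a real variable $t$, which we call a clock. Since the field lines of the Green function of $\dv A\nabla$ are not radial, $t$ grows like $\log(1/|x|)$ near the singular point. A slow dependence of the target metric on $t$ then inflates the sphere on which the hedgehog lives. A target coordinate that drifts under blow-up also appears, with a different mechanism, in White's example \cite{W}.

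The third is to split the singularity. When its clock reaches a prescribed value, the large hedgehog forces a second, much smaller sphere to form two hedgehogs on $\Gamma$. Each has its own clock, and the process starts again. Every step is an open condition, which is why the result holds for all minimizers and is stable.

Theorem \ref{thm2} comes from sliding the minimizer across $\Gamma$. This gives a variational form of the Rellich estimates known for linear transmission problems \cite{EFV}.

The paper is arranged as follows. In \S2 we collect standard facts on minimizers. In \S3 we construct the hedgehog, and in \S4 we prove its stability under blow-up. In \S5 we introduce the clock and the splitting. In \S6 we define the target and prove Theorem \ref{thm1}. In \S7 we prove Theorem \ref{thm2}.

\section{Compactness and small energy regularity}

In \S\S2--6 we have $n=3$, $\Gamma=\{x_3=0\}$, $r=|x|$, $\nu=x/|x|$, and $g=g_\kappa$. Thus
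\[
A=I+\kappa\,\sgn(x_3)\,Q,\qquad Q=\diag(1,-1,0).
\]
Dilations and translations along $\Gamma$ preserve $A$. We write $v_{p,r}=v(p+r\,\cdot)$.

Let $S$ be the unit sphere with $m$ times its round metric, where
\begin{equation}\label{m}
m(y)=1+\delta\big(y_3(y_1^2-y_2^2)+y_1^2y_2^2\big)
\end{equation}
and $\delta>0$ is small. Differences of maps into $S$ are taken in a fixed smooth isometric embedding of $S$ in a Euclidean space. Linear interpolation is done in $\R^3\supset\Sp$. The resulting norms are equivalent.

\begin{lemma}[\cite{HKL2,HL}]\label{proj}
For $w\in H^1(D,\R^3)$ there is $\xi\in B_{1/2}$ such that the central projection $\Pi_\xi$ from $\xi$ onto $\Sp$ satisfies $\int_D|\nabla(\Pi_\xi\circ w)|^2\le C\int_D|\nabla w|^2$. Moreover, $|\Pi_\xi(w)-y|\le C|w-y|$ for all $y\in\Sp$.
\end{lemma}

The first assertion follows by averaging over $\xi$. For the second, note that $\Pi_\xi$ is bounded, Lipschitz near $\Sp$, and the identity on $\Sp$. By hole filling, the lemma gives the universal bound of \cite{HKL2}: if $v$ minimizes $\int|\nabla v|_A^2+V(x,v)$ on $B_r(p)$ among maps into $S$, with $V\ge0$, then
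\begin{equation}\label{univ}
\int_{B_{r/2}(p)}|\nabla v|^2\le Cr+C\int_{B_r(p)}\sup_yV(x,y)\,dx .
\end{equation}

\begin{lemma}\label{comp}
Consider maps from $B_1$ into a product of two-spheres and lines, and functionals
\[
\mathcal F_j(U;D)=\int_D\mathcal Q_j(x,U)[\nabla U]+V_j(x,U)
\]
with Carath\'eodory coefficients. Assume that the quadratic forms $\mathcal Q_j$ are uniformly bounded and uniformly positive, and that $\mathcal Q_j(x,\cdot)\to\mathcal Q(x,\cdot)$ locally uniformly. Assume that $V_j\ge0$, $\sup_yV\in L^1_{\rm loc}$, and $\sup_y|V_j-V|\to0$ in $L^1_{\rm loc}$. Let $U_j$ be bounded in $H^1(B_1)$, with
\[
\mathcal F_j(U_j;D)\le(1+o(1))\,\mathcal F_j(U';D)+o(1)
\]
whenever $U'=U_j$ outside $D\Subset B_1$. Then a subsequence converges, weakly in $H^1(B_1)$ and strongly in $H^1_{\rm loc}$, to a minimizer of the limit functional.

If in addition $V_j=0$, the inequality holds on $D=B_1$ for competitors with the same trace, and the traces converge in $H^1(\partial B_1)$, then the convergence is strong in $H^1(B_1)$ and the limit is minimizing for its boundary values.
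\end{lemma}

\begin{proof}
Let $U$ be a weak and a.e.\ limit. The lower bound for the energies is standard. Let $U'$ agree with $U$ outside $B_s$. Among $k$ disjoint shells just outside $B_s$, one carries energy at most $C/k$ for $U$ and for infinitely many $U_j$. On this shell, interpolate linearly between $U'$ and $U_j$ and project by Lemma \ref{proj}. The cost is $C/k+o(1)$, and inside the shell the energies of $U'$ converge by dominated convergence. Hence $U$ is minimizing. Taking $U'=U$ gives convergence of the energies, and so strong convergence.

For the last assertion, add to the competitor the harmonic extension of the difference of the traces, cut off to a thin collar, and project in that collar.
\end{proof}

\begin{lemma}[\cite{Sh,HKL1}]\label{eps}
There are $\epsilon_0,\beta,C>0$, independent of small $\delta$ and $\kappa$, such that a minimizer $v:B_1\to S$ with $\|\nabla v\|_{L^2(B_1)}\le\epsilon_0$ satisfies
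\[
\|\nabla v_{p,r}\|_{L^2(B_1)}\le Cr^\beta\|\nabla v\|_{L^2(B_1)}\qquad(p\in B_{1/2},\ r\le\tfrac12).
\]
Likewise, a minimizer with Lipschitz boundary values is continuous near a boundary point if its scaled energy is at most $\epsilon_0^2$ on one sufficiently small ball around that point.
\end{lemma}

The blow-up proof in \cite{HKL1}, in the interior and at the boundary, uses only Lemma \ref{proj} and a H\"older estimate for the linear equation. For $\dv A\nabla$ this is De Giorgi's theorem.

\begin{lemma}\label{one}
There is $d_*>0$ such that the following holds for all small $\delta$ and $\kappa$.
\begin{itemize}
\item[(i)] Any two singular points in $B_{1/2}$ of a minimizer $B_1\to S$ are at least $d_*$ apart.
\item[(ii)] A minimizer whose boundary values are sufficiently $C^1$-close to $\nu$ is continuous on $\overline{B_1}$ except at exactly one point.
\end{itemize}
\end{lemma}

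\begin{proof}
We follow \cite{AL}. By Brezis--Coron--Lieb \cite{BCL}, for the Euclidean metric and the round sphere every nonconstant minimizing tangent map has density $8\pi$, and $\nu$ is the unique minimizer for its boundary values.

If (i) fails, there are $\delta_j,\kappa_j\to0$ and minimizers with two singular points whose distance tends to $0$. Rescale by this distance. By \eqref{univ} and Lemmas \ref{comp} and \ref{eps}, we obtain an entire minimizer into the round sphere with two singular points. Its density is $8\pi$ at both points and at infinity. By monotonicity it is homogeneous about both points, so it is constant, a contradiction.

For (ii), let $\delta$, $\kappa$ and the distance of the boundary values from $\nu$ tend to $0$. The minimizers converge to $\nu$ in $H^1(B_1)$, so their singular points tend to $0$ by Lemma \ref{eps}. There is at most one by (i), and at least one because the boundary values have degree one.
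\end{proof}

We now fix such a $\delta$. In \S\S3--4, $o(1)$ refers to $\kappa\to0$.

\section{A minimizing hedgehog on the interface}

Let $\mathcal G$ be the group generated by
\[
R_1x=(-x_1,x_2,x_3),\qquad R_2x=(x_1,-x_2,x_3),\qquad R_3x=(x_2,x_1,-x_3).
\]
It preserves the energy and the function $m$. The conformal vector fields of $\Sp$ are spanned by $e_j^\top=e_j-\nu_j\nu$ and $e_j\times\nu$, $j=1,2,3$. The group $\mathcal G$ fixes no nonzero vector in $\R^3$ and no nonzero conformal field.

The identity $\Sp\to S$ is conformal, hence harmonic. Let $\mathcal L$ be the linearization of the tension field at this map. A holomorphic map minimizes the energy in its homotopy class, and the second variation is that of the $\bar\partial$-energy. So $\mathcal L$ is self-adjoint and nonpositive, and its kernel consists of the conformal fields.

\begin{prop}\label{exist}
For small $\kappa$ there is a $\mathcal G$-equivariant weakly harmonic map $u:(\R^3,g_\kappa)\to S$, homogeneous of degree zero, with $u|_{\Sp}\to\mathrm{id}$ in $W^{2,6}$ as $\kappa\to0$.
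\end{prop}

\begin{proof}
Only the tangential entries of $A$ jump. So for $W^{2,6}$ maps the equation is $A^{ij}\nabla_i\partial_ju=0$ a.e., with no term on $\Gamma$. Write $u=(\nu+\psi)/|\nu+\psi|$ with $\psi$ an equivariant tangent field on $\Sp$, and project the equation to $T\Sp$. This defines a smooth map of $(\psi,\kappa)\in W^{2,6}\times\R$ into equivariant fields in $L^6$. Its $\psi$-derivative at $(0,0)$ is $\mathcal L$, which is invertible on equivariant fields. Now apply the implicit function theorem. The origin is removable, since $|\nabla u|\le C/r$.
\end{proof}

In particular $u|_{\Sp}$ is a diffeomorphism, $C^{1,1/2}$-close to the identity. The function $q=|\partial_1u|^2-|\partial_2u|^2$ is homogeneous of degree $-2$ and odd under $R_3$, so it has mean zero on the equator. Therefore
\[
P_\kappa=\lim_{R\to\infty}\int_{|x'|<R}q(x',-1)\,dx'
\]
exists and tends to $P_0$ as $\kappa\to0$. For $\kappa=0$ we have $q=m(\nu)(\nu_2^2-\nu_1^2)/r^2$, and on the plane $x_3=-1$ we have $dx'=r^2d\sigma/|\nu_3|$. Only the term of \eqref{m} that is odd in $y_3$ contributes, and
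\begin{equation}\label{P}
P_0=\delta\int_{\Sp\cap\{\nu_3<0\}}(\nu_1^2-\nu_2^2)^2\,d\sigma>0 .
\end{equation}
By homogeneity and symmetry, the integral of $q$ over any plane $x_3=s\ne0$, taken in the same sense, is $-\sgn(s)P_\kappa$.

Put $u_p=u(\cdot-p)$. The last term in the next estimate is what pins the singular point to $\Gamma$.

\begin{prop}\label{coer}
Let $\kappa$ be small. Let $v\in H^1_{\rm loc}(\R^3,S)$ be equal to $u$ outside a compact set and continuous on $\R^3\setminus\{p\}$. Then
\begin{equation}\label{coerc}
\mathcal D(v):=\int_{\R^3}\big(|\nabla v|_A^2-|\nabla u|_A^2\big)\ge c\int_{\R^3}|\nabla(v-u_p)|^2+c\,\kappa|p_3| .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1. Decomposition.} Put $\tilde v=v(p+\cdot)$, $\tilde A=A(p+\cdot)$ and $w=\tilde v-u$. At infinity $w=p\cdot\nabla u+o(1/r)$, and $\nabla w\in L^2(\R^3)$. The quantity $\mathcal D(v)$ is the limit, as $R\to\infty$, of
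\[
\int_{B_R}\big(|\nabla\tilde v|_A^2-|\nabla u|_A^2\big)+\int_{B_R}\big(|\nabla\tilde v|_{\tilde A}^2-|\nabla\tilde v|_A^2\big)+\Big(\int_{B_R}-\int_{B_R(p)}\Big)|\nabla u|_A^2 .
\]
Expand the first integral in $w$ and integrate by parts. The resulting term on $\partial B_R$, and also the third term above, converge to linear functions of $p$ that are invariant under $\mathcal G$. These limits therefore vanish. So $\mathcal D(v)=J(w)+K$, where
\[
J(w)=\int|\nabla w|_A^2-2\int\dv(A\nabla u)\cdot w
\]
and $K$ is the limit of the second integral.

\emph{Step 2. $J(w)\ge c\|\nabla w\|_{L^2}^2$.} First let $\kappa=0$, so that $u=\nu$, and write $J_0$ for $J$. On every sphere $\partial B_r$ the map $\tilde v$ has degree one. So its tangential energy is at least twice the area of $S$, which is the tangential energy of $\nu$. With Hardy's inequality this gives
\[
J_0(w)\ge\int|\partial_rw|^2\ge\frac14\int\frac{|w|^2}{r^2}.
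\]
The vector $\Delta\nu$ is normal to $S$, so $|\Delta\nu\cdot w|\le C|w|^2/r^2$. Hence also $J_0(w)\ge\int|\nabla w|^2-C\int|w|^2/r^2$. The two inequalities prove the claim for $\kappa=0$; compare \cite[Lemma 2.1]{BL}.

For $\kappa>0$ write $u=\nu\circ\Psi$, where $\Psi(x)=|x|u(x)\in\R^3$, so that $D\Psi=I+o(1)$. Put $w'=w\circ\Psi^{-1}=\tilde v\circ\Psi^{-1}-\nu$. The vector $\dv(A\nabla u)$ is the $A$-trace of the second fundamental form of $S$ along $u$. After the change of variables, it differs from $\Delta\nu$ by a normal vector of size $o(1)/r^2$. Hardy's inequality gives $J(w)=J_0(w')+o(1)\|\nabla w'\|_{L^2}^2$, and the claim follows.

\emph{Step 3. Estimate of $K$.} By the symmetry $R_3$ we may assume $d=p_3>0$. Then $\tilde A-A$ equals $2\kappa Q$ on the layer $\Sigma=\{-d<x_3<0\}$ and vanishes elsewhere. Thus
\[
K\ge2\kappa P_\kappa d-4\kappa\Big|\int_\Sigma Q^{ij}\partial_iu\cdot\partial_jw\Big|-2\kappa\|\nabla w\|_{L^2}^2 .
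\]
Split the middle integral by a cut-off that equals $1$ on $B_d$ and $0$ outside $B_{2d}$. The inner part is at most $Cd^{1/2}\|\nabla w\|_{L^2}$. In the outer part we integrate by parts in $x_1$ and $x_2$, which bounds it by
\[
C\int_{\Sigma\setminus B_d}\big(|\nabla^2u|+r^{-2}\big)|w| .
\]
On the dyadic shell $r\sim\rho$, the first factor has $L^6$-norm at most $C\rho^{-3/2}$, and $\Sigma$ has measure at most $Cd\rho^2$. Also $\|w\|_{L^6}\le C\|\nabla w\|_{L^2}$. So the shell contributes at most $Cd^{2/3}\rho^{-1/6}\|\nabla w\|_{L^2}$, and the sum over $\rho=2^kd$ is at most $Cd^{1/2}\|\nabla w\|_{L^2}$. Altogether
\[
\mathcal D(v)\ge(c-2\kappa)\|\nabla w\|_{L^2}^2+2\kappa P_\kappa d-C\kappa d^{1/2}\|\nabla w\|_{L^2}.
\]
For small $\kappa$, \eqref{coerc} follows from \eqref{P} and Young's inequality.
\end{proof}

\begin{cor}\label{unique}
For small $\kappa$, the map $u$ is the unique minimizer on $B_1$ for its boundary values.
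\end{cor}

\begin{proof}
Extend a minimizer $v$ by $u$ outside $B_1$. By Lemma \ref{one}(ii), Proposition \ref{coer} applies. Since $\mathcal D(v)\le0$, we get $v=u_p$. Since $v=u$ outside $B_1$, we get $p=0$.
\end{proof}

\section{Decay estimates near the hedgehog}

In this section we show that $u$ attracts nearby minimizers under blow-up. When $\kappa=0$ there are six neutral directions, given by the conformal fields. Two of them are excluded by stationarity along $\Gamma$. The function $m$ has been chosen so that the other four decay when $\kappa>0$.

We begin with a Rellich identity. On $\{\pm x_3>0\}$ use the coordinates
\[
y^\pm=\Big(\frac{x_1}{\sqrt{1\pm\kappa}},\ \frac{x_2}{\sqrt{1\mp\kappa}},\ x_3\Big),
\]
in which $\dv A\nabla$ is the Laplacian. A map $\omega$ that is homogeneous of degree zero can be regarded as a map on each of the round hemispheres $S_\pm=\{|y^\pm|=1,\ \pm x_3>0\}$. Let $\tau^\pm(\omega)$ be its tension field there, so that $A^{ij}\nabla_i\partial_j\omega=|y^\pm|^{-2}\tau^\pm(\omega)$. On $S_\pm$ use Mercator coordinates $(\varphi_\pm,z)$, with $z$ increasing in $x_3$ and $z=0$ on the equator.

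At the point $x=(\cos\varphi,\sin\varphi,0)$ put
\[
G_{33}=|\partial_3\omega|^2,\qquad G_{\varphi\varphi}=|\partial_\varphi\omega|^2,\qquad G_{3\varphi}=\langle\partial_3\omega,\partial_\varphi\omega\rangle,
\]
and $\rho_\pm=|y^\pm|$. With $D=\sqrt{1-\kappa^2}$ and $c_\varphi=\cos2\varphi$, we have
\begin{equation}\label{rho}
\rho_\pm^2=\frac{1\mp\kappa c_\varphi}{D^2},\qquad\frac{d\varphi_\pm}{d\varphi}=\frac1{D\rho_\pm^2},\qquad\sin2\varphi_\pm=\frac{D\sin2\varphi}{1\mp\kappa c_\varphi}.
\end{equation}

\begin{lemma}\label{rellich}
Let $X^\pm=X^\pm_\varphi\partial_{\varphi_\pm}+X^\pm_z\partial_z$ be conformal vector fields on $\overline{S_\pm}$, and let $\omega\in H^2(\Sp,S)$. Then $\mathcal I(\omega):=\sum_\pm\int_{S_\pm}\langle\tau^\pm(\omega),d\omega(X^\pm)\rangle$ is given by
\begin{align*}
\mathcal I(\omega)={}&-\int_0^{2\pi}(X_\varphi^+\rho_+-X_\varphi^-\rho_-)\,G_{3\varphi}\,d\varphi\\
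&-\frac1{2D}\int_0^{2\pi}\Big[X_z^+\big(G_{33}-(1-\kappa c_\varphi)G_{\varphi\varphi}\big)-X_z^-\big(G_{33}-(1+\kappa c_\varphi)G_{\varphi\varphi}\big)\Big]d\varphi .
\end{align*}
\end{lemma}

\begin{proof}
The stress tensor is trace free in two dimensions. So the divergence theorem turns the integral over $S_\pm$ into
\[
\mp\int\Big[X_\varphi^\pm\langle\partial_z\omega,\partial_{\varphi_\pm}\omega\rangle+\tfrac12X_z^\pm\big(|\partial_z\omega|^2-|\partial_{\varphi_\pm}\omega|^2\big)\Big]d\varphi_\pm .
\]
Now substitute $\partial_z\omega=\rho_\pm\partial_3\omega$, $\partial_{\varphi_\pm}\omega=D\rho_\pm^2\partial_\varphi\omega$, and \eqref{rho}.
\end{proof}

Every minimizer $v$ is stationary under variations parallel to $\Gamma$. That is, for $i=1,2$ and every test function $\zeta$,
\begin{equation}\label{force}
\int\big(|\nabla v|_A^2\,\partial_i\zeta-2A^{kl}\langle\partial_lv,\partial_iv\rangle\partial_k\zeta\big)=0 .
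\end{equation}
Let $w$ be a Jacobi field along $u$ on a punctured ball, that is, a solution of the linearized equation. Let $\ell_i(w)$ be the linearization at $u$ of the left side of \eqref{force}, where $\zeta=1$ near $0$. The linearized stress is divergence free, so $\ell_i(w)$ does not depend on $\zeta$. Hence it is invariant under dilations of $w$.

\begin{prop}\label{jacobi}
For small $\kappa>0$ there are $C,\beta_1>0$ with the following property. If $w\in H^1(B_1)$ is a Jacobi field along $u$ on $B_1\setminus\{0\}$ and $\ell_1(w)=\ell_2(w)=0$, then
\[
\|w(\vartheta\,\cdot)\|_{L^2(B_1)}\le C\vartheta^{\beta_1}\|w\|_{H^1(B_1)}\qquad(0<\vartheta<\tfrac12).
\]
\end{prop}

\begin{proof}
\emph{Step 1. Reduction to six modes.} Identify $T_u\Sp$ with $T_\nu\Sp$ by orthogonal projection. The Jacobi operator sends $r^\lambda\psi(\nu)$ to $r^{\lambda-2}\mathcal L_\kappa(\lambda)\psi$. Here $\mathcal L_\kappa(\lambda)$ is quadratic in $\lambda$, $\mathcal L_0(\lambda)=\lambda^2+\lambda+\mathcal L$, and
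\[
\|(\mathcal L_\kappa(\lambda)-\mathcal L_0(\lambda))\psi\|_{L^2}\le o(1)\big(\|\psi\|_{H^2}+|\lambda|^2\|\psi\|_{L^2}\big).
\]
Fix $b\in(0,\frac12)$ with $b^2+b$ smaller than the first nonzero eigenvalue of $-\mathcal L$. In the strip $-\frac12\le\operatorname{Re}\lambda\le b$, the only pole of $\mathcal L_0(\lambda)^{-1}$ is a simple pole of rank six at $0$. Outside a small disc around $0$ we have $\|\psi\|_{H^2}+|\lambda|^2\|\psi\|_{L^2}\le C\|\mathcal L_0(\lambda)\psi\|_{L^2}$.

For small $\kappa$ this estimate persists. By the operator form of Rouch\'e's theorem, $\mathcal L_\kappa$ has eigenvalues of total multiplicity six in the strip, and they tend to $0$. The corresponding power-logarithmic solutions form a six-dimensional space $\mathcal V_\kappa$, invariant under dilations and under $\mathcal G$. As $\kappa\to0$ it converges, in $H^2_{\rm loc}(\R^3\setminus\{0\})$, to the space $\mathcal V_0$ of conformal fields.

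Hardy's inequality gives $w/r\in L^2$. Tangential difference quotients and the equation give the corresponding weighted $H^2$ bounds. Take the Mellin transform of a cut-off of $w$ on the line $\operatorname{Re}\lambda=-\frac12$, and move the contour to $\operatorname{Re}\lambda=b$. This is Kondrat'ev's expansion (see \cite{KM}), and it yields
\[
w=w^0+w^1,\qquad w^0\in\mathcal V_\kappa,\qquad\|w^0\|+\|r^{-3/2-b}w^1\|_{L^2(B_{1/2})}\le C\|w\|_{H^1(B_1)} .
\]
Since $w^1$ decays and $\ell_i$ is dilation invariant, $\ell_i(w^1)=0$. So $\ell_1(w^0)=\ell_2(w^0)=0$.

\emph{Step 2. Reduction to four pure powers.} Let $\kappa=0$. Moving $\nu$ along a conformal field $X$ changes the pulled-back metric at the rate $\dv(mX)$ times the round metric. Taking $\zeta$ radial, we find
\[
\ell_i(X)=-2\int_{\Sp}\nu_i\dv(mX)=2\int_{\Sp}m\,X\cdot e_i^\top .
\]
By the symmetries of $m$, the common kernel of $\ell_1$ and $\ell_2$ in $\mathcal V_0$ is spanned by
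\begin{equation}\label{four}
e_3^\top,\qquad e_1\times\nu,\qquad e_2\times\nu,\qquad e_3\times\nu .
\end{equation}
These four fields have four different pairs of parities under $R_1$ and $R_2$. So for small $\kappa$ the common kernel in $\mathcal V_\kappa$ is a sum of four lines, each invariant under dilations. Each line is spanned by a field $r^\lambda\psi(\nu)$, where $\lambda$ is real, $\lambda\to0$, and $\psi\to X$ in $H^2(\Sp)$, with $X$ one of the fields \eqref{four}. It remains to show that $\lambda>0$ in each case.

\emph{Step 3. The sign of $\lambda$.} We shall choose conformal fields $X^\pm$ that converge to $X$. Differentiate Lemma \ref{rellich} at $\omega=u$ in the direction $\psi$, and denote this derivative by a dot. We have $\tau^\pm(u)=0$. Also $\mathcal L_\kappa(\lambda)\psi=0$ gives $\mathcal L_\kappa(0)\psi=-\lambda(\psi+o(1))$. Therefore
\begin{equation}\label{Idot}
\dot{\mathcal I}=-\lambda\Big(\int_{\Sp}m|X|^2+o(1)\Big).
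\end{equation}
By the trace theorem, in $L^2$ of the equator,
\begin{equation}\label{Gdot}
\dot G_{33}\to\dv(mX),\qquad\dot G_{\varphi\varphi}\to\dv(mX),\qquad\dot G_{3\varphi}\to0 .
\end{equation}
Below, $O(\cdot)$ stands for functions of $\varphi$ that do not depend on $\omega$.

\emph{Case I: $X$ is one of the first three fields in \eqref{four}.} Let $X^\pm$ be given by the same formula in the coordinates $y^\pm$. On the equator $X_\varphi^\pm=0$ and $X_z^\pm=X_3+O(\kappa)$, where $X_3=X\cdot e_3$. So
\[
\mathcal I=\int_0^{2\pi}\Big[-\kappa X_3c_\varphi G_{\varphi\varphi}+O(\kappa)(G_{33}-G_{\varphi\varphi})+O(\kappa^2)G_{\varphi\varphi}\Big]d\varphi .
\]
By \eqref{m}, $\dv(mX)=\delta X_3c_\varphi$ on the equator. Hence \eqref{Gdot} gives
\[
\dot{\mathcal I}=-\kappa\delta\int_0^{2\pi}X_3^2c_\varphi^2\,d\varphi+o(\kappa)<0 .
\]

\emph{Case II: $X=e_3\times\nu$.} Here the sign is decided at second order. Choose
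\[
X_\varphi^\pm+iX_z^\pm=1\pm\frac\kappa2\,e^{\pm2i(\varphi_\pm+iz)} .
\]
These fields are holomorphic and extend smoothly to the pole of $S_\pm$. On the equator,
\[
X_\varphi^\pm\rho_\pm=1+O(\kappa^2),\qquad X_z^\pm=\frac\kappa2\sin2\varphi_\pm=\frac{\kappa D\sin2\varphi}{2(1\mp\kappa c_\varphi)} .
\]
So the terms with $G_{\varphi\varphi}$ cancel exactly, and
\[
\mathcal I=\int_0^{2\pi}\Big[-\frac{\kappa^2\sin4\varphi}{4(1-\kappa^2c_\varphi^2)}\,G_{33}+O(\kappa^2)G_{3\varphi}\Big]d\varphi .
\]
By \eqref{m}, $\dv(mX)=\partial_\varphi m=\frac\delta2\sin4\varphi$ on the equator. Hence
\[
\dot{\mathcal I}=-\frac{\pi\delta\kappa^2}8+o(\kappa^2)<0 .
\]
In both cases \eqref{Idot} gives $\lambda>0$.
\end{proof}

From now on $\kappa>0$ is small and fixed, and constants may depend on it.

\begin{theorem}\label{stable}
There is $\delta_0>0$ with the following property. If $v:B_1\to S$ is a minimizer with $\|v-u\|_{L^2(B_1)}\le\delta_0$, then there is $p\in\Gamma\cap B_{1/8}$ such that
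\[
\|v_{p,r}-u\|_{H^1(B_1)}\to0\quad\text{as }r\to0,
\]
uniformly with respect to $v$.
\end{theorem}

\begin{proof}
Put $\varepsilon(v)=\|v-u\|_{L^2(B_1)}$. We claim that there are $\vartheta\in(0,\frac18)$ and $C$ such that, whenever $\varepsilon(v)$ is small,
\begin{equation}\label{half}
\varepsilon(v_{p',\vartheta})\le\tfrac12\varepsilon(v)\quad\text{for some }p'\in\Gamma\text{ with }|p'|\le C\varepsilon(v).
\end{equation}
Iterating \eqref{half}, the centers converge to a point $p\in\Gamma$ with $|p|\le C\delta_0$, and $v_{p,r}\to u$ in $L^2_{\rm loc}$ uniformly. By \eqref{univ} and Lemma \ref{comp} the convergence holds in $H^1(B_1)$. So it suffices to prove \eqref{half} for large $j$ along any sequence of minimizers $v_j$ with $\varepsilon_j=\varepsilon(v_j)\to0$, with $\vartheta$ and $C$ independent of the sequence.

\emph{Step 1. An $H^1$ bound.} By Lemmas \ref{comp} and \ref{eps}, $v_j\to u$ locally uniformly on $B_1\setminus\{0\}$. By Lemma \ref{one}(i) and the degree, $v_j$ has exactly one singular point $p_j$ in $B_{7/8}$, and $p_j\to0$.

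Let $\xi_j=v_j-u$. Away from the origin $\nabla u$ is bounded, so subtracting the two equations gives $|\dv A\nabla\xi_j|\le C(|\xi_j|+|\nabla\xi_j|+|\nabla\xi_j|^2)$. Since $\xi_j$ is uniformly small there, Caccioppoli's argument gives $\|\xi_j\|_{H^1(B_{3/4}\setminus B_{1/2})}\le C\varepsilon_j$.

Let $\zeta$ be a cut-off equal to $1$ on $B_{1/2}$ and supported in $B_{3/4}$, and let $\Pi$ be the nearest point projection onto $S$. Put
\[
v_j^{\rm in}=\Pi(u+\zeta\xi_j),\qquad v_j^{\rm out}=\Pi(u+(1-\zeta)\xi_j).
\]
When the energy densities are expanded around $u$ on the annulus, the terms linear in $\xi_j$ cancel in
\[
E(v_j^{\rm in})+E(v_j^{\rm out})-E(v_j)-E(u).
\]
So this expression is at most $C\varepsilon_j^2$. Since $E(v_j)\le E(v_j^{\rm out})$, we get $\mathcal D(v_j^{\rm in})\le C\varepsilon_j^2$. Proposition \ref{coer} gives
\[
\int_{\R^3}|\nabla(v_j^{\rm in}-u_{p_j})|^2+|p_j\cdot e_3|\le C\varepsilon_j^2 .
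\]
The part of the integral outside $B_1$ is at least $c|p_j|^2$, so $|p_j|\le C\varepsilon_j$. Let $p_j'$ be the projection of $p_j$ to $\Gamma$. By scaling, $\int_{\R^3}|\nabla(u_{p_j}-u_{p_j'})|^2\le C|p_j\cdot e_3|\le C\varepsilon_j^2$. With Sobolev's inequality we conclude that
\[
w_j=\varepsilon_j^{-1}\big(v_j(p_j'+\cdot)-u\big)\quad\text{satisfies}\quad\|w_j\|_{H^1(B_{1/4})}\le C .
\]

\emph{Step 2. Linearization.} Let $w$ be a weak limit of $w_j$; it is tangent to $S$ along $u$. The maps $v_j(p_j'+\cdot)$ and $u$ are minimizers, so both satisfy the harmonic map equation and \eqref{force}. Away from $0$, the nonlinear remainders in these relations are $O(\varepsilon_j^2)$ in $L^1$. So $w$ is a Jacobi field with $\ell_1(w)=\ell_2(w)=0$. Choose $\vartheta$ by Proposition \ref{jacobi} so that $\|w(\vartheta\,\cdot)\|_{L^2(B_1)}\le\frac14$. Since $w_j\to w$ in $L^2$, \eqref{half} follows.
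\end{proof}

We take $\delta_0$ smaller than half the $L^2(B_1)$-distance from $u$ to the constant maps.

\section{Splitting of a singular point}

Let $\alpha$ be a smooth one-form on $S$. For a map $v$ into $S$, we regard $v^*\alpha$ as a vector field, and consider the linear equation
\begin{equation}\label{clock}
\dv A(\nabla t+v^*\alpha)=0
\end{equation}
for a real function $t$, the clock. The next lemma is false for $\kappa=0$.

\begin{lemma}\label{runs}
We can choose $\alpha$ so that, for $v=u$, equation \eqref{clock} has a solution
\[
t_*=\log(1/r)+\psi(\nu),\qquad\psi\in C^1(\Sp).
\]
\end{lemma}

\begin{proof}
Consider the operator $(c_0,\psi)\mapsto r^2\dv A\nabla(-c_0\log r+\psi)$ from $\R\times(W^{2,6}(\Sp)/\R)$ to $L^6(\Sp)$. For $\kappa=0$ it is $-c_0+\Delta\psi$, so it is invertible for small $\kappa$. Hence for every $\alpha$ there is a solution $c_0\log(1/r)+\psi$, which depends linearly on $\alpha$. It suffices to find $\alpha$ with $c_0\ne0$.

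Let $\Phi$ be the Green function of $\dv A\nabla$ on $\R^3$ with pole at $0$. It is positive, continuous away from $0$, and homogeneous of degree $-1$. Suppose that $c_0=0$. The vector field
\[
Z=\Phi A(\nabla\psi+u^*\alpha)-\psi A\nabla\Phi
\]
is homogeneous of degree $-2$, so $\int_{\Sp}\dv Z=0$. This reads $\int_{\Sp}A\nabla\Phi\cdot u^*\alpha=0$. If this held for all $\alpha$, then $A\nabla\Phi$ would be radial, since $u|_{\Sp}$ is a diffeomorphism. Then $\Phi=c_\pm/|y^\pm|$ on the two sides. This contradicts the continuity of $\Phi$ on $\Gamma$, because $\rho_+/\rho_-$ is not constant.
\end{proof}

Fix this $\alpha$. The map $(u,t_*)$ is a homeomorphism from $\R^3\setminus\{0\}$ onto $S\times\R$. For a pair $U=(v,t)\in H^1(B_1,S\times\R)$, let $\bar t$ be the mean of $t$ over $B_1$, and define
\begin{align*}
\act(U)&=\|v-u\|_{H^1(B_1)}+\|\nabla(t-t_*)\|_{L^2(B_1)},\\
\pas(U)&=\|\nabla v\|_{L^2(B_1)}+\|\nabla t\|_{L^2(B_1)} .
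\end{align*}
We think of $U$ as active if the first quantity is small, and as passive if the second is. We call $U$ \emph{free} if $v$ is a minimizer and $t$ solves \eqref{clock}.

We shall use a standard linear estimate. Let $\dv A\nabla z=\dv F$, and put
\[
N_z(r)^2=\frac1r\int_{B_r(p)}|\nabla z|^2,\qquad N_F(r)^2=\frac1r\int_{B_r(p)}|F|^2 .
\]
Comparison with the homogeneous equation and De Giorgi's theorem give, after decreasing $\beta$,
\begin{equation}\label{camp}
N_z(\vartheta r)\le C\vartheta^{2\beta}N_z(r)+C\vartheta^{-1/2}N_F(r)\qquad(0<\vartheta<1).
\end{equation}
By iteration, if $N_F$ is bounded, tends to $0$, or is $O(r^\beta)$, then the same is true of $N_z$, with uniform bounds. The means of $z$ over $B_r(p)$ and $B_{r/2}(p)$ differ by at most $CN_z(r)$.

\begin{lemma}\label{free}
Let $U=(v,t)$ be free on $B_1$.
\begin{itemize}
\item[(i)] If $\|v-u\|_{L^2}\le\delta_0$ and $\|\nabla t\|_{L^2}\le K$, then there is $p\in\Gamma\cap B_{1/8}$ such that
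\[
\act(U_{p,r})\to0,\qquad\frac{\overline{t_{p,r}}-\bar t}{\log(1/r)}\to1\qquad\text{as }r\to0 .
\]
The convergence is uniform for fixed $K$.
\item[(ii)] If $\pas(U)\le\epsilon_0$, then for all $p\in B_{1/8}$ and $r\le\frac18$,
\[
\pas(U_{p,r})\le Cr^\beta\pas(U),\qquad|\overline{t_{p,r}}-\bar t|\le C\pas(U).
\]
\end{itemize}
\end{lemma}

\begin{proof}
For (i), take $p$ from Theorem \ref{stable} and apply \eqref{camp} to $z=t-t_*(\cdot-p)$. Here $F=A(u_p^*\alpha-v^*\alpha)$, and $N_F\to0$ uniformly. For (ii), use Lemma \ref{eps} and apply \eqref{camp} to $z=t$.
\end{proof}

By this lemma we can fix $\theta\in(0,\frac18)$ and $C_1$ with two properties. First, $C\theta^\beta<1$ in (ii). Second, every free pair with $\act(U)\le\delta_0$ satisfies $\act(U_{p,\theta})<\delta_0$ and $1<\overline{t_{p,\theta}}-\bar t<C_1$ for some $p\in\Gamma\cap B_{1/8}$.

Next we construct the potential by which one hedgehog creates two others. Let $b_1=e_1/2$, $b_2=-e_1/2$ and $\rho=\frac18$.

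\begin{lemma}\label{forcing}
There is a nonnegative $W\in C_c^\infty(S\times\R\times S)$ such that
\[
V_*(x,y)=W(u(x),t_*(x),y)\,|\nabla u(x)|_A^2
\]
vanishes for $x\in B_\rho(b_1)\cup B_\rho(b_2)$, and every minimizer $v$ of $\int_{B_1}|\nabla v|_A^2+V_*(x,v)$ satisfies $\|v_{b_k,\rho}-u\|_{L^2(B_1)}\le\delta_0$ for $k=1,2$.
\end{lemma}

\begin{proof}
Let $V_M(x,y)=M|y-u(x-b_k)|^2$ on the shell $O_k=B_{2\rho}(b_k)\setminus\overline{B_\rho(b_k)}$, $k=1,2$, and let $V_M=0$ elsewhere. We claim that as $M\to\infty$, minimizers $v$ for the potential $V_M$ converge to $u_{b_k}$ in $L^2(B_\rho(b_k))$.

Fix $b=b_k$, take all balls centered at $b$, and put $I(s)=\int_{B_s}|\nabla v|_A^2+V_M(x,v)$. Let $\rho\le s<s'\le2\rho$. Compare $v$ with the map that equals $u_b$ on $B_s$ and is the projected interpolation between $u_b$ and $v$ on $B_{s'}\setminus B_s$. By the last assertion of Lemma \ref{proj}, the potential of the interpolation is at most $C$ times that of $v$. So, with $C$ independent of $M$,
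\begin{equation}\label{fill}
I(s')\le E(u_b;B_s)+C\big(I(s')-I(s)\big)+C\int_{B_{s'}\setminus B_s}\Big(|\nabla u_b|^2+\frac{|v-u_b|^2}{(s'-s)^2}\Big).
\end{equation}
Hole filling gives $I(3\rho/2)\le C$. Hence any weak limit $v_\infty$ equals $u_b$ on $B_{3\rho/2}\setminus B_\rho$. Divide this shell into $j$ shells of equal width, and apply \eqref{fill} on one where $I(s')-I(s)\le C/j$. Letting $M\to\infty$ and then $j\to\infty$, we get $E(v_\infty;B_\rho)\le E(u_b;B_\rho)$. By Corollary \ref{unique}, $v_\infty=u_b$, which proves the claim.

Fix $M$ so that the required inequalities hold with $\delta_0/2$. On $O_1\cup O_2$ the map $(u,t_*)$ is a homeomorphism onto its image, and $|\nabla u|_A^2$ is bounded above and below. So $V_M$ can be approximated, in the norm $\int\sup_y|\cdot|\,dx$, by potentials $V_*$ of the stated form that are supported in the shells. By \eqref{univ} and Lemma \ref{comp}, a sufficiently close approximation has the required property.
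\end{proof}

A \emph{configuration} consists of two pairs $U_1=(v_1,t_1)$ and $U_2=(v_2,t_2)$ on $B_1$, of the following kind. Both pairs satisfy \eqref{clock}, and $\bar t_1=\bar t_2=0$. One pair, $U_i$, is free. For the other, which we call \emph{forced}, $v_j$ minimizes
\begin{equation}\label{forced}
\int_{B_1}|\nabla v|_A^2+\chi\,W(v_i,t_i+c,v)\,|\nabla v_i|_A^2
\end{equation}
for some constants $\chi\in[0,1]$ and $c\in\R$. The case of two free pairs is $\chi=0$.

Given $\delta_1,r_0>0$, we consider two properties that any two pairs $(U_1,U_2)$ may have.
\begin{itemize}
\item[(P1)] There is $p\in\Gamma\cap B_{1/8}$ with $\act((U_1)_{p,\theta})<\delta_0$ and $\pas((U_2)_{p,\theta})<\delta_1$. Passing from $B_1$ to $B_\theta(p)$ increases the mean of $t_1$ by an amount in $(1,C_1)$, and changes the mean of $t_2$ by less than $\frac1{100}$.
\item[(P2)] There are $p_1,p_2\in\Gamma\cap B_{1/4}$ and $r\in(r_0,\frac18)$ with $|p_1-p_2|>4r$, such that $\pas((U_1)_{p_k,r})<\delta_1$ and $\act((U_2)_{p_k,r})<\delta_0$ for $k=1,2$.
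\end{itemize}
Both properties are open under the convergence of Lemma \ref{comp}. The condition
\begin{equation}\label{state}
\act(U_1)\le\delta_0,\qquad\pas(U_2)\le\delta_1
\end{equation}
is closed under it and gives an $H^1$ bound modulo constants. In Lemma \ref{comp} the clocks also converge strongly, by the linear equation \eqref{clock}. So the configurations that satisfy \eqref{state} form a compact set. If $c\to\pm\infty$, the potential in \eqref{forced} tends to $0$ in $L^1_{\rm loc}$, and the limit has $\chi=0$.

\begin{prop}\label{config}
There are $\delta_1,L,r_0>0$ such that the following holds for every configuration satisfying \eqref{state}.
\begin{itemize}
\item[(i)] If $U_2$ is free, or if $U_2$ is forced with $c\le-L$, then {\rm(P1)} holds.
\item[(ii)] If $U_2$ is forced with $\chi=1$ and $-L\le c\le-L+C_1$, then {\rm(P2)} holds.
\end{itemize}
\end{prop}

\begin{proof}
(i) Let $\delta_1\le\epsilon_0$ be so small that $C\delta_1<\frac1{100}$ in Lemma \ref{free}(ii). If $U_2$ is free, then its part of (P1) holds for every $p\in B_{1/8}$. The potential acting on $U_1$ then has $L^1$-norm at most $C\|W\|_\infty\delta_1^2$. Free pairs satisfy the part of (P1) that concerns $U_1$, by the choice of $\theta$. By compactness, so does $U_1$ if $\delta_1$ is small. Fix such a $\delta_1$.

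If $U_2$ is forced and $c\to-\infty$, every limit consists of two free pairs. So (P1) holds for $c\le-L$ once $L$ is large.

(ii) We first show that for large $L$, (P2) holds with $r_0=0$. Otherwise there is a sequence of counterexamples with $c\to-\infty$; we omit the index. Take $p$ from Lemma \ref{free}(i) for $U_1$.

The mean of $t_1$ over $B_r(p)$ is continuous in $r$, is bounded by $Cr^{-3/2}$, and tends to $+\infty$ as $r\to0$. So there is a radius $r$ at which the mean of $t_1+c$ equals $\overline{t_*}$, and these radii tend to $0$ along the sequence. By Lemma \ref{free}(i),
\[
(v_1,t_1+c)_{p,r}\to(u,t_*)\quad\text{in }H^1(B_1).
\]
Hence the rescaled potentials in \eqref{forced} converge to $V_*$.

By \eqref{univ}, the scaled energies of $v_1$ on balls centered at $p$ are bounded. By \eqref{univ} again, so are those of $v_2$, and by \eqref{camp}, so are those of $t_2$. Therefore, along a subsequence and modulo constants in the clock, $(U_2)_{p,r}$ converges in $H^1_{\rm loc}(B_1)$ to a pair $U'=(v',t')$. Here $v'$ is minimizing for the potential $V_*$, and $t'$ solves \eqref{clock}.

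By Lemma \ref{forcing}, $U'$ is free on $B_\rho(b_k)$, and Lemma \ref{free}(i) applies to it there. We obtain points $p_k\in\Gamma\cap B_{\rho/8}(b_k)$ with $\act(U'_{p_k,s})\to0$ as $s\to0$. The pair $(u,t_*)$ is $C^1$ near $p_k$, so also $\pas((u,t_*)_{p_k,s})\to0$. Fix $s$ small. Then (P2) holds far along the sequence, with the points $p+rp_k$ and the radius $rs$. This is a contradiction.

Now fix $L$ so large that both parts hold. Since (P2) is open and the set of configurations in (ii) is compact, one $r_0>0$ serves for all of them.
\end{proof}

\section{Cantor sets of singular points}

We now build a target whose minimizers look like configurations at every scale. It depends on small parameters $f,\eta>0$ and a large parameter $T$. For a pair $U=(v,t)$ put
\[
e(U)=|\nabla v|_A^2+f^2|\nabla t+v^*\alpha|_A^2 .
\]
Choose smooth $2$-periodic functions $\Lambda:\R\to[\eta^2,1]$ and $\chi:\R\to[0,1]$ such that
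\begin{gather*}
\Lambda=\eta^2\text{ on }[-\tfrac13,\tfrac13],\qquad\Lambda=1\text{ on }[\tfrac23,\tfrac43],\\
\chi=1\text{ on }[\tfrac34,\tfrac54],\qquad\operatorname{supp}\chi\subset(\tfrac23,\tfrac43)+2\mathbb Z .
\end{gather*}
Let $W_T(y,t,y')=\sum_{k\in\mathbb Z}W(y,t-kT,y')$. Let $h$ be the smooth metric on $(S\times\R)^2$ for which the energy density of $U=(U_1,U_2)$ is
\begin{equation}\label{h}
\begin{split}
&\Lambda(\sigma)\,e(U_1)+\Lambda(1-\sigma)\,e(U_2)\\
&\quad+\eta^2\chi(\sigma)\,W_T(U_1,v_2)|\nabla v_1|_A^2+\eta^2\chi(1-\sigma)\,W_T(U_2,v_1)|\nabla v_2|_A^2,
\end{split}
\end{equation}
where $\sigma=(t_1-t_2)/T$. This metric is $2T$-periodic in $t_1$ and in $t_2$, so it descends to $N=\Sp\times\Sp\times\mathbb T^2$. It is also invariant under the exchange
\begin{equation}\label{swap}
(v_1,t_1,v_2,t_2)\longmapsto(v_2,t_2,v_1,t_1-T),
\end{equation}
which replaces $\sigma$ by $1-\sigma$. An $H^1$ map from a ball into a circle has a real $H^1$ lift, so we may work on $(S\times\R)^2$.

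Call $U$ a \emph{near-minimizer} if, on every subdomain, its energy is at most $1+1/T$ times that of any competitor. This property is preserved by \eqref{swap} and by rescaling about points of $\Gamma$. Fix $y_0\in S$, and let $\phi_*=(u,\,t_*+T/2,\,y_0,\,0)$ on $\partial B_1$.

\begin{prop}\label{main}
Let $f$ be small, then $\eta$ small depending on $f$, and then $T$ large depending on $f$ and $\eta$. Let $U$ be a near-minimizer on $B_1$.
\begin{itemize}
\item[(i)] If \eqref{state} holds, $|\bar t_2|\le T/25$ and $-T/10\le\bar t_1\le T-L$, then {\rm(P1)} holds.
\item[(ii)] If \eqref{state} holds, $|\bar t_2|\le T/25$ and $T-L\le\bar t_1\le T-L+C_1$, then {\rm(P2)} holds.
\item[(iii)] If $U$ is near-minimizing for its boundary values, and these are within $1/T$ of $\phi_*$ in $H^1(\partial B_1)$, then \eqref{state} holds, $|\bar t_1-T/2-\overline{t_*}|<1$ and $|\bar t_2|<1$.
\end{itemize}
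\end{prop}

\begin{proof}
Suppose that (i) or (ii) fails. Then there are counterexamples for a sequence $f\to0$, for each such $f$ along a sequence $\eta\to0$, and for each such pair along a sequence $T\to\infty$. We subtract the means of the clocks and pass to the three limits in turn, using Lemma \ref{comp} and taking subsequences. Each limit preserves \eqref{state} and the failure of the conclusion.

\emph{Step 1: $T\to\infty$.} The numbers $(\bar t_1-\bar t_2)/T$ converge to some $\sigma_0\in[-0.14,1.04]$. The metrics converge locally uniformly. In the limit $\sigma$ is replaced by the constant $\sigma_0$, and each $W_T$ by a translate of $W$ or by $0$. So the limit map minimizes either a sum of constant multiples of $\int e(U_1)$ and $\int e(U_2)$, or
\begin{equation}\label{lim1}
\int e(U_i)+\eta^2\Big(e(U_j)+\chi\,W(v_i,t_i+c,v_j)|\nabla v_i|_A^2\Big),
\end{equation}
where $\{i,j\}=\{1,2\}$ and $\chi\in[0,1]$ is constant. The first alternative is equivalent to \eqref{lim1} with $\chi=0$.

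If $i=1$ and $\chi>0$, then $\sigma_0>\frac23$, so $\bar t_1>T/2$. Only the term $k=1$ of $W_T$ can then survive, and $c=\lim(\bar t_1-T)$. Thus $c\le-L$ in case (i). In case (ii), $\sigma_0\in[0.96,1.04]$, so $i=1$, $\chi=1$ and $-L\le c\le-L+C_1$.

\emph{Step 2: $\eta\to0$.} Vary only $U_i$ in \eqref{lim1}. The integrand for $U_i$ tends uniformly to $e$, so $U_i$ converges strongly in $H^1_{\rm loc}$ to a minimizer of $\int e$. Now vary only $U_j$, and divide by $\eta^2$. The potentials converge in $L^1_{\rm loc}$, so $U_j$ converges to a minimizer of $\int e(U_j)+\chi W(v_i,t_i+c,v_j)|\nabla v_i|_A^2$. The potential does not involve $t_j$, so both limit clocks satisfy \eqref{clock}.

\emph{Step 3: $f\to0$.} Vary only $v_i$, and then only $v_j$. The clock term contributes at most $Cf^2\int(|\nabla t|^2+|\nabla v|^2)$ to the energy of a competitor $v$, so Lemma \ref{comp} applies. The clocks converge strongly by \eqref{clock}. The limit is a configuration that contradicts Proposition \ref{config}.

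For (iii), subtract $T/2$ from $t_1$ and let $T\to\infty$. Now $\sigma_0=\frac12$, so the coupling terms disappear. By the last part of Lemma \ref{comp}, $U$ converges in $H^1(B_1)$. In the limit $U_2=(y_0,0)$, and $U_1$ minimizes $\int e$ with boundary values $(u,t_*)$. Then $E(v_1)\le E(u)+Cf^2$. As $f\to0$, Corollary \ref{unique} gives $v_1\to u$ in $H^1(B_1)$, and \eqref{clock} gives $t_1\to t_*$ in $H^1(B_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $f$, $\eta$ and a large $T$ as in Proposition \ref{main}. Let $\phi$ be a smooth map whose lift is within $1/(2T)$ of $\phi_*$ in $H^1(\partial B_1)$. If $\epsilon$ is small, every minimizer in part (i) or (ii) of the theorem has a lift $U$ that satisfies the hypothesis of Proposition \ref{main}(iii).

Call a ball $B_r(p)$ with $p\in\Gamma$ \emph{good} if, after applying a power of \eqref{swap}, the map $U_{p,r}$ satisfies \eqref{state} and
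\[
-T/10\le\bar t_1\le T-L,\qquad|\bar t_2|\le T/50 .
\]
By Proposition \ref{main}(iii), $B_1$ is good. We show that every good ball contains two smaller ones.

Starting from a good ball, apply Proposition \ref{main}(i) as long as $\bar t_1\le T-L$. Each step increases $\bar t_1$ by more than $1$, so there are at most $2T$ steps. Hence $\bar t_2$ changes by at most $T/50$ in total, and $|\bar t_2|\le T/25$ throughout. We arrive at a ball to which Proposition \ref{main}(ii) applies. It gives two balls on which $U_2$ is active and $U_1$ is passive. Passing to these balls changes the means of the clocks by at most $C_2=Cr_0^{-3/2}$, which does not depend on $T$. After the exchange \eqref{swap}, \eqref{state} holds on both balls, and
\[
|\bar t_1|\le T/25+C_2\le T/10,\qquad|\bar t_2|\le L+C_1+C_2\le T/50 .
\]
So both balls are good.

Put $c_*=\theta^{2T}r_0$. We have shown that a good ball of radius $r$ compactly contains two good balls, with radii between $c_*r$ and $r/8$, at distance at least $c_*r$ from each other. Iterating from $B_1$ gives $2^k$ balls in generation $k$, and in the limit a Cantor set $K\subset\Gamma$. Two points of $K$ that first lie in different balls in generation $k$ are at least $c_*^k$ apart. Hence
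\[
\dim K\ge d_0:=\frac{\log2}{\log(1/c_*)}>0 .
\]
Every point of $K$ lies in arbitrarily small good balls. On each of them, one of the two sphere components of $U$ is, after rescaling, within $\delta_0$ of $u$ in $L^2$. By the choice of $\delta_0$, its oscillation on that ball is bounded below. So $K\subset\sing U$. This proves (i) and (ii).

For $n\ge4$, regard $U$ as a map on $B_1\times(0,1)^{n-3}$ that does not depend on the last variables. By Fubini's theorem it is minimizing for the matrix $A'=\diag(A,I_{n-3})$, which belongs to the metric $(\det A')^{1/(n-2)}(A')^{-1}$. Its singular set contains $K\times(0,1)^{n-3}$.
\end{proof}

\section{Interfaces with an ordered jump}

In this section $n\ge3$, $N$ is any closed manifold, and the jump of $g$ is ordered. Away from $\Gamma$ the metric is Lipschitz and the theory of \cite{SU1} applies. So we work near a point of $\Gamma$.

We first put $A$ in a normal form. Flatten $\Gamma$ to $\{x_n=0\}$. Let $V^\pm=A^\pm e_n$ on $\Gamma$, and let $\varrho_s$ be a standard mollifier on $\R^{n-1}$. On $\{\pm y_n>0\}$ make the substitution
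\[
x=(y',0)+y_n\,(\varrho_{|y_n|}*V^\pm)(y').
\]
Locally this is bi-Lipschitz, and it is $C^{1,1}$ on each side. Let $B^\pm$ be the Schur complement of $A^\pm_{nn}$ in $A^\pm$. On $\Gamma$ the new coefficient matrix is $\diag(A^\pm_{nn}B^\pm,1)$, and $A_{nn}^\pm B^\pm=\det(\gamma^\pm)(\gamma^\pm)^{-1}=a^\pm$. After a dilation, and a reflection if necessary, we may therefore assume that $U$ is minimizing on $B_1$, that $A$ is Lipschitz on each closed half ball, and that
\begin{equation}\label{normal}
A^\pm(x',0)=\diag(a^\pm(x'),1),\qquad a^+-a^-\ge c_0I>0 .
\end{equation}

If $Y$ is a compactly supported Lipschitz vector field with $Y_n=0$ on $\Gamma$, then $x\mapsto x+sY(x)$ preserves both sides for small $|s|$. Minimality gives
\begin{equation}\label{stat}
\Big|\int|\nabla U|_A^2\dv Y-2A^{ij}\partial_iY^k\langle\partial_kU,\partial_jU\rangle\Big|\le C\int|Y||\nabla U|^2 .
\end{equation}

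\begin{lemma}\label{layer}
For all small $\varepsilon>0$,
\[
\frac1\varepsilon\int_{B_{1/8}\cap\{0<x_n<\varepsilon\}}|\nabla U|^2\le C\int_{B_1}|\nabla U|^2 .
\]
\end{lemma}

\begin{proof}
Let $\zeta\ge0$ be a cut-off equal to $1$ on $B_{1/2}$. Compare $U$ with $U(x+\varepsilon\zeta(x)e_n)$, and change variables to $y=x+\varepsilon\zeta e_n$. The competitor's energy becomes that of $U$ for the coefficients $A(y)+O(\varepsilon)$, except on the set where $x_n<0<y_n$. There the coefficients are $A(y)-\diag(a^+-a^-,0)+O(\varepsilon)$. This set contains $B_{1/4}\cap\{0<y_n<\varepsilon\}$. Writing $\nabla'$ for the tangential gradient, we get from minimality
\[
c_0\int_{B_{1/4}\cap\{0<x_n<\varepsilon\}}|\nabla'U|^2\le C\varepsilon\int_{B_1}|\nabla U|^2 .
\]
Now let $\zeta$ equal $1$ on $B_{1/8}$ and be supported in $B_{1/4}$. Use $Y=\zeta\min(x_n^+/\varepsilon,1)e_n$ in \eqref{stat}. By \eqref{normal},
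\[
\frac1\varepsilon\Big|\int_{\{0<x_n<\varepsilon\}}\zeta\big(|\nabla'U|_{a^+}^2-|\partial_nU|^2\big)\Big|\le C\int_{B_1}|\nabla U|^2 .
\]
This bounds the normal derivative as well.
\end{proof}

Along a sequence $\varepsilon\to0$, the measures $\varepsilon^{-1}|\nabla U|^2dx$ on $B_{1/8}\cap\{0<x_n<\varepsilon\}$ converge to a finite measure $\mu$ on $\Gamma$. The averages $\varepsilon^{-1}\int_0^\varepsilon U\,dx_n$ converge to the trace of $U$. By Jensen's inequality the trace is in $H^1(\Gamma\cap B_{1/8})$, and
\begin{equation}\label{trace}
|\nabla'(U|_\Gamma)|^2\,d\mathcal H^{n-1}\le\mu .
\end{equation}
The measure $\mu$ controls the failure of monotonicity.

\begin{lemma}\label{mono}
For $x_0\in\Gamma\cap B_{1/16}$ and small $r>0$,
\[
r^{2-n}\int_{B_r(x_0)}|\nabla U|^2\le C\int_{B_1}|\nabla U|^2+C\,\mathcal P(x_0),\qquad\mathcal P(x_0):=\int|x-x_0|^{3-n}\,d\mu(x).
\]
\end{lemma}

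\begin{proof}
Translate $x_0$ to $0$. Let $A_0=A^\pm(0)$ on the two sides, and let $\rho_\pm(x)^2=A^\pm(0)^{-1}x\cdot x$. Let $\xi$ be a smooth nonincreasing function with $\xi=1$ on $[0,\frac12]$ and $\xi=0$ on $[1,\infty)$. Put
\[
I(r)=\sum_\pm\int_{\{\pm x_n>0\}}\xi(\rho_\pm/r)\,|\nabla U|_{A_0}^2 .
\]
The fields $\xi(\rho_\pm/r)\,x$ need not agree on $\Gamma$. We join them inside the upper layer, by taking
\[
Y=\big[\chi_\varepsilon\,\xi(\rho_+/r)+(1-\chi_\varepsilon)\,\xi(\rho_-/r)\big]x,\qquad\chi_\varepsilon=\min(x_n^+/\varepsilon,1).
\]
The term of $\nabla Y$ that contains $\nabla\chi_\varepsilon$ is at most $Cr/\varepsilon$. It is supported in the part of the layer that lies in an annulus $D_r=\{r/C\le|x|\le Cr\}$. Freezing the coefficients in \eqref{stat} costs at most $Cr(I+rI')$. Letting $\varepsilon\to0$, we obtain
\[
rI'-(n-2)I\ge2\sum_\pm\int_{\{\pm x_n>0\}}\frac{|\xi'(\rho_\pm/r)|}{r\rho_\pm}\,|x\cdot\nabla U|^2-Cr(I+rI')-Cr\,\mu(D_r).
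\]
Hence $(e^{Cr}r^{2-n}I)'\ge-Cr^{2-n}\mu(D_r)$. Integration in $r$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We claim that $x_0\in\Gamma\cap B_{1/16}$ is a regular point if $\mathcal P(x_0)<\infty$. By Lemma \ref{mono}, the maps $U_{x_0,r}$ have locally bounded energy. By Luckhaus' compactness theorem \cite{Lu}, any sequence of them with $r\to0$ has a subsequence that converges strongly in $H^1_{\rm loc}(\R^n)$. The limit $U_\infty$ is a minimizer for the coefficients $A^\pm(x_0)$, and its scaled energies at the origin are bounded. By \eqref{trace},
\[
r^{3-n}\int_{\Gamma\cap B_r(x_0)}|\nabla'(U|_\Gamma)|^2\le\int_{B_r(x_0)\setminus\{x_0\}}|x-x_0|^{3-n}\,d\mu\to0 .
\]
So $U_\infty$ is constant on $\Gamma$.

On each half space, $U_\infty$ is thus a minimizer for a constant metric with constant boundary values. Such maps satisfy the monotonicity formula at boundary points, and the homogeneous ones are constant \cite{SU2}. Applying this to a blow-down shows that $U_\infty$ is constant. Hence $r^{2-n}\int_{B_r(x_0)}|\nabla U|^2\to0$. By the small energy theorem for bounded measurable metrics \cite{Sh}, $U$ is H\"older continuous near $x_0$. This proves the claim.

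If $n=3$, then $\mathcal P$ is finite everywhere. So the closed set $\sing U$ does not meet $\Gamma$, and it is discrete by \cite{SU1}. This proves (ii).

Let $n\ge4$ and $s>n-3$. Outside a set of dimension at most $s$, we have $\mu(B_r(x_0))=O(r^s)$, and then $\mathcal P(x_0)<\infty$. So $\dim(\sing U\cap\Gamma)\le n-3$, which proves (i).

Finally, assume \eqref{jump}. Then $a^+=k^{n-2}a^-$, so $\rho_+$ and $\rho_-$ are proportional on $\Gamma$. Multiply $\rho_-$ by a constant so that they agree there. The proof of Lemma \ref{mono} then needs no transition layer, and gives a monotonicity formula at points of $\Gamma$, as in \cite{LW}. Its radial term shows that tangent maps at such points are homogeneous.

Suppose that $\dim(\sing U\cap\Gamma)>n-4$. Federer's dimension reduction (see \cite{SU1,Si}), applied to $\sing U\cap\Gamma$, gives a nonconstant homogeneous minimizer that is invariant along an $(n-3)$-dimensional subspace of $\Gamma$. Choose linear coordinates on $\Gamma$, adapted to this subspace, in which $a^-=I$ and $a^+=k^{n-2}I$. The map then defines a minimizer on $\R^3$, for an ordered jump, with a singular point on the interface. This contradicts (ii), and (iii) follows.
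\end{proof}

\end{document}
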